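\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CF}{\underline{CF}}
\newcommand{\Kos}{\mathrm{Kos}}

\begin{document}
\title[Instanton and Heegaard Floer homology]{Instanton and Heegaard Floer homology agree when the triple product vanishes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kronheimer and Mrowka conjectured that sutured instanton homology is isomorphic to sutured Floer homology over the complex numbers. We prove this for every balanced sutured manifold whose triple intersection form vanishes. This includes all links in $S^3$ and all closed three-manifolds with first Betti number at most two. For an arbitrary balanced sutured manifold, we show that the two theories differ at most by a rank one twisting of the coefficients.
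\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove the conjecture of Kronheimer and Mrowka \cite[Conjecture 7.24]{KM1} for all links in the three-sphere.

\begin{thm}\label{thm:links}
For every link $L$ in $S^3$, there is an isomorphism
\[ KHI(L)\cong \widehat{HFL}(L;\C) \]
that preserves the relative Alexander multi-grading.
\end{thm}

Dowlin \cite{Do} and Nahm \cite{Na} constructed spectral sequences from Khovanov homology to knot Floer homology, over $\Q$ and $\Z/2$ respectively. These are the counterparts of the spectral sequence to instanton knot homology \cite{KM2}, and Theorem \ref{thm:links} identifies the targets in characteristic zero.

Theorem \ref{thm:links} follows from a statement about sutured manifolds. The \emph{triple product} of $M$ is the alternating form $\Lambda^3H_2(M;\Z)\to\Z$ that counts triple intersections of closed surfaces.

\begin{thm}\label{thm:main}
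Let $(M,\gamma)$ be a balanced sutured manifold whose triple product vanishes. Then
\[ SHI(M,\gamma)\cong SFH(M,\gamma;\C) \]
as vector spaces relatively graded by $H_1(M)/\mathrm{torsion}$.
\end{thm}

The hypothesis holds if $b_2(M)\le 2$, and it passes to submanifolds. It also holds for the double branched cover $\Sigma(L)$ of any link, because the covering involution preserves the orientation and acts by $-1$ on $H^1$. Using Scaduto's spectral sequence \cite{Sc}, we obtain the following. Its second part is the rational rank inequality predicted in \cite{ORS}.

\begin{cor}
If the triple cup product of a closed three-manifold $Y$ vanishes, then $\dim I^\#(Y;\C)=\dim\widehat{HF}(Y;\C)$. For every link $L\subset S^3$, the rank of its reduced odd Khovanov homology is at least $\dim\widehat{HF}(\Sigma(L);\Q)$.
\end{cor}

The main difficulty comes from closed surfaces. If $H_2(M)\neq0$, then sutured Floer homology is one fiber of a complex $\CF$ over $\C[H_2(M)]$, and the dimension can jump at this fiber. Drilling out the closed surfaces only detects the generic fiber. We first show, with no hypothesis on $M$, that instanton homology is also a fiber of $\CF$, in a derived sense. Call a $\Z/2$-graded differential module over $\C[H_2(M)]$ a \emph{rank one module} if its homology is one-dimensional.

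\begin{thm}[Theorem \ref{thm:simul}]\label{thm:twist}
For every balanced sutured manifold $(M,\gamma)$, there are rank one modules $\K_\chi$, for $\chi\in\mathrm{Hom}(H_2(M),\Z)$, and a relatively graded isomorphism
\[ SHI(M,\gamma)\cong\bigoplus_{\s}H\bigl(\CF(M,\gamma,\s)\otimes_{\C[H_2(M)]}\K_{c_1(\s)}\bigr). \]
\end{thm}

The same modules can be used for finitely many manifolds that are related by suitable surgeries. If the triple product vanishes, we determine them by comparing $M$ with connected sums involving $S^1\times S^2$.

The conjecture has been verified for many families; see for instance \cite{ABDS,BS3,LY1}. The closest general results are the equality of graded Euler characteristics, due to Li and Ye \cite{LY2}, and the theorem of Baldwin, Li, and Ye \cite{BLY} that $\dim SHI$ is at most the number of generators of an admissible diagram. We use their tangle constructions throughout; upgrading them to an isomorphism was proposed in \cite{BLY}. The use of the Bruhat order to study positive domains comes from Sarkar \cite{Sa} and Manolescu and Sarkar \cite{MS}.

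\subsection{Organization}
Section \ref{sec:prelim} collects the facts we need about the two theories. In Section \ref{sec:rect}, we construct Heegaard diagrams whose generators form a poset that is locally a Bruhat order. We also show that, after adding lines to the diagram, this poset factors through a torus up to homotopy. In Section \ref{sec:coeff}, we convert a differential on such a poset into a coefficient system.

We prove the main theorems in Section \ref{sec:proofs}, assuming that instanton homology is computed by a differential on this poset (Proposition \ref{prop:inst}). That proposition is proved in Sections \ref{sec:cube} and \ref{sec:inst}.

\subsection{Future directions}
We do not determine the modules $\K_\chi$ when the triple product is nonzero, so the conjecture remains open in that case. The triple product is itself a class in $H^3$ of the group $H_2(M)$, and so defines a nontrivial rank one module. We see no formal reason why it should not appear. Our isomorphisms depend on choices, and we do not compare cobordism maps.

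\subsection{Conventions and notations}
Complexes are over $\C$ and $\Z/2$-graded. Sutured manifolds are connected and balanced unless they result from a cutting operation; if some component is unbalanced, then the Floer homology is zero by convention. Attaching a \emph{contact $1$-handle} is the inverse of decomposing along a product disk. It changes neither Floer theory, and it does not change $H_2$ or the triple product. Hence we may assume that $\partial M$ is connected. A \emph{graded dimension} is an element of $\Z[H_1(M)/\mathrm{torsion}]$ up to translation. We omit the orientation reversals in statements about bypasses, since they do not affect graded dimensions.

\section{Preliminaries on the two Floer theories}\label{sec:prelim}

\subsection{Sutured Floer homology}
We allow the curves of a sutured diagram $(\Sigma,\alpha,\beta)$ \cite{Ju1} to be properly embedded \emph{arcs}. This means that a band is attached to $\Sigma$ at the two ends of each arc, and that the arc is closed up through its band. The band cancels the corresponding $2$-handle. Thus adding a $\beta$ arc turns a strip of $R_+$ into a strip of $R_-$, and adding an $\alpha$ arc does the opposite. A region is \emph{blocked} if it meets $\partial\Sigma$. Two generators lie in the same \emph{class} $\s$ if there is a domain between them.

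Let $\CF(M,\gamma,\s)$ be the complex of an admissible diagram with coefficients in $\C[H_2(M)]$. It is free, and area gives it a finite filtration whose associated graded differential is zero. The homomorphism $c_1(\s)$ sends a periodic domain $P$ to its Maslov index $e(P)+2n_x(P)$, for any $x\in\s$.

We use the canonical orientations \cite{AM}, which come from the Lie group framings of the tori. These framings are products of the tangent framings of the curves. Hence, up to rescaling generators, signs do not change if we add constant coordinates to all disks, or alter the curves away from the boundaries of the disks. With these orientations, the complex of $\#^bS^1\times S^2$ is the Koszul resolution $\Kos(\Z^b)$ of $\C$ over $\C[\Z^b]$.

\subsection{Sutured instanton homology}
We use the following facts.
\begin{enumerate}
\item[(I1)] \cite{Li,GL,Wa} A properly embedded surface $S$ grades $SHI(M,\gamma)$, by the eigenvalues of $\mu(\bar S)$ for an extension $\bar S$ to a closure. Pushing $\partial S$ across $\gamma$ to create a bigon shifts the grading by an amount that only depends on the type of the bigon. Together, these gradings form a relative grading by $H_1(M)/\mathrm{torsion}$.
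\item[(I2)] \cite{KM1,Li,GL} The summand in the highest possible $S$-degree is the instanton homology of the decomposition along $S$, compatibly with the gradings. For a disk $D$ that meets $\gamma$ in four points, there are only two possible degrees. They are adjacent, and give the decompositions along $D$ and $-D$; see also \cite[Proposition 3.3]{BLY}. A ball has dimension $1$ if it has one suture, and $0$ otherwise.
\item[(I3)] \cite[Proposition 3.1]{BLY}, \cite{LY2} If every region of a diagram is blocked, then $\dim SHI$ is the number of generators. The graded Euler characteristics of $SHI$ and $SFH$ always agree up to sign and translation.
\end{enumerate}
The analogue of (I2) holds for $SFH$ \cite{Ju2}.

\subsection{Slits}
A \emph{slit} is a properly embedded arc $c\subset\Sigma$ that meets $\alpha\cup\beta$ exactly once, at a point of an $\alpha$ or $\beta$ arc. The disk $c\times I$ meets $\gamma$ in four points. Decomposing along it turns the strip of that arc into a dead end on one side of the disk. Hence the two decompositions are represented by cutting $\Sigma$ along $c$ and keeping one of the two halves of the arc. The complex $\CF$ splits in the same way, since no domain covers $c$.

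\begin{lem}\label{lem:parent}
Let $\gamma_0,\gamma_1$ be balanced sutures on $N$, with $\partial N$ connected. There is a diagram with disjoint slits, representing a suture on $N\cup(1\text{-handles})$, with the following property. Keeping the first half at every slit gives $(N,\gamma_0)$, and keeping the second half at every slit gives $(N,\gamma_1)$.
\end{lem}

\begin{proof}
Triangulate $\partial N$ so that both sutures are subcomplexes. Collapse $R_+(\gamma_i)$ to a graph that contains all its vertices, and add trees that reach the remaining vertices. We get a spanning subgraph $A_i$ whose neighborhood is isotopic to $R_+(\gamma_i)$. Both sutures are balanced, so $A_0$ and $A_1$ have the same number of edges.

Take a diagram, possibly unbalanced, for the suture whose positive region is a neighborhood of $A_0\cup A_1$. The cocores of the edges of $A_1\setminus A_0$ are $\beta$ arcs that turn this suture into $\gamma_0$. Those of $A_0\setminus A_1$ turn it into $\gamma_1$. Pair up the arcs of the two families, and join the two arcs of each pair through a new band. The cocores of the new bands are the slits.
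\end{proof}

\subsection{Tunnels}
Let $T\subset M$ be a properly embedded arc with exterior $M_T$ and meridian $m_T$. Assume that $H_2(M_T)\to H_2(M)$ is an isomorphism, or equivalently that $T$ is rationally null-homologous. If the ends of $T$ lie in $R_+$ and $R_-$, we get a suture $\gamma_T=\gamma\cup m_T$ on $M_T$. If we slide the ends onto $\gamma$, we get sutures $\Gamma_n$, which run through the tunnel in two strands with $n$ twists. The sutures $(\Gamma_n,\Gamma_{n+1},\gamma_T)$ form a bypass triple \cite[Section 3.2]{LY1}.

\begin{lem}\label{lem:tunnel}
The following hold as $n\to\infty$.
\begin{enumerate}
\item The graded dimension of $SHI(M_T,\Gamma_n)$, pushed forward to $M$, is $n$ times that of $SHI(M,\gamma)$, up to an error of bounded total size.
\item Let $S\subset M_T$ be a surface with $S\cdot m_T=1$. For $n-O(1)$ values of $\lambda$, the summand of $S$-degree $\lambda$ is isomorphic to $SHI(M,\gamma)$, preserving the gradings of surfaces that miss a meridian of the tunnel. The other summands have bounded total dimension.
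\item The complex $\CF(M_T,\Gamma_n)$ is homotopy equivalent to the sum of $n-O(1)$ copies of $\CF(M,\gamma)$ and a complex of bounded rank, compatibly with classes and with $c_1$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Lemmas 3.21 and 3.22]{LY1}, the surgery triangle of $m_T$ gives an exact sequence
\[ 0\to SHI(M_T,\Gamma_n)\to SHI(M_T,\Gamma_{n+1})\to SHI(M,\gamma)\to0 \]
for large $n$. It preserves the gradings of surfaces that miss the twisting region, as in \cite[Lemma 2.2]{BLY}. This proves (1).

The $S$-degrees of the two bypass maps from $\Gamma_n$ to $\Gamma_{n+1}$ differ by one. Each map is an isomorphism except within a bounded distance of one end of the range of $S$-degrees \cite[Section 3.2]{LY1}. So all the middle summands have the same graded dimension, independently of $n$, and (2) follows from (1).

For (3), we follow the proof of the large surgery formula \cite[Theorem 4.1]{OS}. Choose an admissible diagram for $M$ in which $T=\{p\}\times I$. Periodic domains vanish at $p$. To represent $\Gamma_n$, remove a disk around $p$ and add arcs $\alpha_0,\beta_0$ from this hole to the old boundary, with $\beta_0$ winding $n$ times around the hole. Let $\delta$ be a circle around the hole in the middle of the winding region. Replacing $\beta_0$ by $\delta$ gives a stabilized diagram for $M$.

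The class of $m_T$ has infinite order. So with boundedly many exceptions, a class that contains generators consists of the generators of one class of $M$, each paired with one point of $\alpha_0\cap\beta_0$ in the winding region. Each class of $M$ occurs in this way $n-O(1)$ times. On such a class, the small triangles for the change from $\beta_0$ to $\delta$ give a bijection of generators, and all other triangles have larger area. Hence the triangle map is an isomorphism of complexes.
\end{proof}

\section{Rectilinear diagrams}\label{sec:rect}

\subsection{The diagrams}
Let $F$ be a square in the plane with small disks, called \emph{holes}, removed. We shrink the holes whenever convenient, and think of them as points. We consider diagrams with three kinds of curves:
\begin{itemize}
\item vertical $\alpha$ arcs in $F$;
\item horizontal $\beta$ arcs in $F$, which we call \emph{free};
\item closed $\beta$ curves $\delta_1,\dots,\delta_b$, which we call \emph{loops}.
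\end{itemize}
A loop alternately runs along a horizontal arc in $F$, called a \emph{segment}, and through the band of an $\alpha$ arc. Each band is used in this way at most once, and the $\alpha$ arcs whose bands are used are \emph{linked}.

\begin{defn}
Such a diagram is \emph{rectilinear} if the following hold.
\begin{enumerate}
\item[(R1)] Different arcs and segments lie on different lines. Each hole contains at most one end of an $\alpha$ arc or free arc. Two holes lie on a common horizontal or vertical line only if they are the ends of an arc or segment.
\item[(R2)] At each end of a linked arc, the loop crosses the arc at a point, called a \emph{corner}, just before both bend into the band. They cross at least three more times inside the band, so a row of bigons joins the two corners.
\item[(R3)] Call a linked arc \emph{stepped} if the adjoining segments leave it to the right at the top and to the left at the bottom. Every loop has a stepped arc, and every linked arc that crosses a segment away from its corners is stepped.
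\item[(R4)] The loops are null-homologous in the handlebody $F\times I$.
\end{enumerate}
\end{defn}

The corners and the crossings in the bands are the \emph{nodes}. At a node, two opposite quadrants are blocked. At a corner, one of the other two quadrants is a bigon, and we call the last one \emph{inner}. We orient the plane so that rectangles go from their northeast and southwest vertices to their northwest and southeast vertices.

Every unblocked region is a rectangle or a bigon in a band, so the diagram is nice \cite{SW}. By (R4), $H_1(M)=H_1(F)$, and $H_2(M)$ has a basis of periodic domains $P_i$ whose $\beta$ boundary is $\delta_i$. The multiplicities of $P_i$ in the bigons along $\delta_i$ alternate between $1$ and $-1$, and $P_j$ vanishes there for $j\ne i$. In particular, the diagram is admissible.

\begin{prop}\label{prop:rect}
Suppose that $\partial M$ is connected and that $M$ is obtained from a handlebody $H$ by attaching $2$-handles along curves that are null-homologous in $H$. Then, after attaching contact $1$-handles, $(M,\gamma)$ has a rectilinear diagram.
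\end{prop}

\begin{proof}
\emph{Step 1: a planar diagram.} Isotope $\gamma$ so that the $2$-handles are attached along curves $\delta_i\subset R_+$, and push a finger of $R_-$ along each side of each $\delta_i$. Write $H=F\times I$ with $F$ planar, so that $\partial H$ consists of a top and a bottom. Isotope the bottom to a thin neighborhood of a graph whose vertices lie in $R_-$. We require that every edge crosses $\gamma$, that the graph crosses every component of $\gamma$ and every $\delta_i$, and that it crosses $\delta_i$ only between the two fingers. Then $R_+$ meets the bottom in strips, each of which contains at most one strand of $\bigcup\delta_i$.

Each component of the intersection of $R_-$ with the top is a disk adjacent to the bottom, together with some strips. Enlarge the bottom by these disks. Now $R_-$ meets the top in strips. The cores of the two families of strips are $\alpha$ arcs and free arcs that represent $(H,\gamma)$, and the $\delta_i$ run through distinct $\alpha$ bands.

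\emph{Step 2: moving the turns to the sides.} Attach bands to $F$, keeping it planar, so that every end of an $\alpha$ arc or free arc lies on a hole of its own. These bands are contact $1$-handles. Draw $F$ so that the $\alpha$ arcs are vertical and the holes have distinct heights. By an isotopy of the loops near the bands, create corners such that every linked arc is stepped.

Choose a path from the bottom of the square to its top that is monotone in height and passes through all the holes. Make the $\beta$ curves transverse to it and horizontal near it. Then stretch them horizontally away from the path. They are now horizontal except for \emph{turns}, which lie to the left or to the right of all $\alpha$ arcs and holes.

A \emph{cross} is an $\alpha$ arc and a free arc that meet once and end on four new holes. Inserting a small cross into a blocked region only attaches contact $1$-handles. For each side of each segment, insert a cross near one end of the segment. Push its free arc as a finger along that side, and then horizontally until its tip has passed all $\alpha$ arcs and holes. Now every turn of a loop has a free turn immediately inside it.

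\emph{Step 3: removing the turns.} Consider an outermost turn on the left; the right side is symmetric. Suppose that it is free. Push the tip of its strip across the outer edge of the top, onto the bottom. The part of $R_+$ in front of the tip becomes a new strip. In the diagram, the turn is cut open, and a new $\alpha$ arc crosses the two resulting arcs near their ends. Draw this arc vertically, move the new ends to holes of their own, and pull the remaining turns past it. Only the turns that were nested inside cross it.

If the turn belongs to a loop, do the same to the free turn immediately inside it. The loop lies in the part of $R_+$ in front of the tip, so the new arc is linked. Both adjoining segments leave it to the right. If no turn of a loop was nested inside, then (R3) still holds.

Otherwise, make the new arc stepped by an isotopy at its lower end: the loop crosses the arc, turns back, and crosses it again before entering the band. This creates one new turn. Insert a cross into the blocked region on the other side of the arc, and push its free arc as a finger into this turn. The new turn contains no turn of a loop, so removing it will create no further turns. Hence the process terminates. A small perturbation gives (R1).
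\end{proof}

\subsection{The poset of generators}
Let $D$ be a rectilinear diagram. Write $x\ge y$ if there is a domain from $x$ to $y$ with nonnegative multiplicities. This makes the generators a poset $\mathcal P(D)$.

Let $\phi$ be a domain from $x$ to $y$, possibly with real coefficients. Its two possibly nonzero multiplicities $m,m'$ at a node $p$ satisfy
\begin{equation}\label{eq:node}
m+m'=\pm(1_{p\in x}-1_{p\in y}).
\end{equation}
The sign only depends on $p$. Call $p$ a \emph{source} if it is positive, and a \emph{sink} otherwise. If $\phi$ is integral and nonnegative, then at most one of $m,m'$ is nonzero. So its boundary along $\delta_i$ never passes through a node.

Let $Q_i$ be the set of nodes and open segments of $\delta_i$. Give it the order generated by placing each source above its two neighbors and each sink below them. Its order complex is homotopy equivalent to a circle. Put $Q=\prod_iQ_i$, so that $\pi_1(Q)=H_2(M)$. Recording the positions of a generator on the loops gives an order preserving map
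\[ q:\mathcal P(D)\to Q. \]
The universal cover of $Q$ pulls back to the cover of $\mathcal P(D)$ that defines $\CF$.

A \emph{weight} is a nonzero function $\xi$ from the unblocked regions to $\Z_{\ge0}$ whose linear extension vanishes on periodic domains.

\begin{lem}\label{lem:poset}
\leavevmode
\begin{enumerate}
\item If $\phi$ is a domain from $x$ to $y$ and $\xi(\phi)\ge0$ for every weight $\xi$, then $x\ge y$. The nonnegative domain from $x$ to $y$ is unique.
\item The Heegaard Floer differential $\partial_0$ has coefficient $\pm1$ on the covering relations of $\mathcal P(D)$, and $0$ elsewhere. For $y<x$, the subquotient complex spanned by the interval $[y,x]$ is acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
By Farkas' lemma, $\phi+\sum t_iP_i\ge0$ for some real numbers $t_i$. Apply \eqref{eq:node} to a node of $\delta_i$ inside a band that belongs to neither $x$ nor $y$. Both adjacent bigons must have multiplicity zero. This determines $t_i$ and shows that it is an integer, which proves (1).

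For (2), let $\phi\ge0$ go from $x$ to $y$. Its boundary along each loop lies in one closed segment or in the side of one bigon. In the first case, keep that segment and erase the rest of the loop. In the second case, every element of $[y,x]$ has a point on that bigon. Erase the loop and the corresponding linked arc; this removes a factor with at most two elements from $[y,x]$.

Extend the remaining arcs to full lines. We get a planar grid, in which the multiplicities of a domain are the differences of the rank matrices of two permutations. So the order there is the Bruhat order. A permutation between $y$ and $x$ is joined to $x$ by a domain that vanishes near the holes, so its points lie on the original arcs. Thus $[y,x]$ is the product of a Bruhat interval and a Boolean lattice, which is again a Bruhat interval. Its covering relations are the empty rectangles and bigons, which proves the first claim \cite{SW}.

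A nontrivial Bruhat interval is the augmented face poset of a regular CW ball \cite{BW,Bj}. Any nonzero incidence numbers with $\partial^2=0$ agree with the cellular ones after rescaling the cells. Hence the complex is acyclic.
\end{proof}

\subsection{Spectators}
A \emph{spectator} is a new horizontal or vertical arc that runs across the whole square and misses the holes. Adding equally many of each kind to $D$ gives a rectilinear diagram $D'$, with the same $H_1$, the same periodic domains, and the same $Q$. A \emph{parking} is a set $w$ of intersection points of spectators, one on each spectator, all of which lie in blocked regions of $D$.

Domains of $D$ vanish near $w$. So $x\mapsto x\cup w$ identifies $\mathcal P(D)$ with a convex subposet of $\mathcal P(D')$, compatibly with $\partial_0$.

\begin{prop}\label{prop:spect}
One can add spectators to $D$ so that the following holds. For each class $\s$ of $D$ that contains a generator, there are a parking $w_\s$ and an order preserving map $\sigma_\chi:Q\to\mathcal P(D')$, which depends only on $\chi=c_1(\s)$, such that
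\[ x\cup w_\s\le\sigma_\chi(q(x))\quad\text{for all }x\in\s. \]
\end{prop}

\begin{proof}
Enlarge the square so that $D$ has an empty margin. We add spectators in groups of four, which bound a rectangle. A group has two states, given by the two pairs of opposite vertices. Their classes differ by the sum of the circles around the holes inside the rectangle. Each group will have a default state that is parked.

\emph{Step 1: changing the class.} Consider thin rectangles that run across $D$ from margin to margin, so that both states are parked. Such a rectangle can be chosen to contain any single hole that is not at a corner, or the holes at any two consecutive corners of a loop. The quotient of $H_1(F)$ by the resulting classes is generated by $b$ elements. These classes do not change $c_1$.

Next, consider a rectangle with three vertices in the margin and one vertex $z$ elsewhere. Its default state is the one that avoids $z$. Switching states changes $c_1(P_i)$ by twice the multiplicity of $P_i$ at $z$. The two inner quadrants of a stepped arc of $\delta_i$ have multiplicities $1$ and $-1$ in $P_i$, and $0$ in the other $P_j$. So these groups change $c_1$ by any element of $2\Z^b$. It follows that the thin rectangles generate exactly the classes that preserve $c_1$, and that the two kinds together realize every change of class.

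\emph{Step 2: reaching every element of $Q$.} Fix $a\in Q$. Occupy the nodes specified by $a$. Match each remaining $\alpha$ arc with a new horizontal line that crosses it. Match each free arc, and each segment specified by $a$, with a new vertical line that crosses it. There are equally many new lines of the two kinds. Pair them up, and complete each pair to a group by two lines in the margin, which we match with each other. This gives a generator that maps to $a$.

Using Steps 1 and 2 finitely many times, we get a diagram $D_1$ with the following property. For each relevant $\chi$, there is one class of $D_1$ that contains a generator $x_a$ with $q(x_a)=a$ for every $a\in Q$, and a parked copy of every class $\s$ with $c_1(\s)=\chi$.

\emph{Step 3: domination.} Let $x,y$ be generators of $D_1$ in the same class, with $q(x)\ge q(y)$. There is a unique domain from $x$ to $y$ whose boundary on each loop is the short path between their positions. It is nonnegative in the regions that touch a node. Let $B$ bound the absolute values of the multiplicities of all these domains.

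Call a rectangle in $F$ \emph{good} if it contains no hole or node, and its northwest and southeast vertices lie in blocked regions of $D_1$. Let $z$ be a point in the closure of an unblocked region that touches no node. We claim that $z$ lies in the interior of a good rectangle.
\begin{itemize}
\item If $z$ is not on an $\alpha$ arc, move vertically in both directions until entering a blocked region, and thicken this path. If $z$ is not on a $\beta$ curve, do the same horizontally.
\item If $z$ is a crossing on a free arc or an unlinked $\alpha$ arc, thicken that arc, stopping just before its ends.
\item Otherwise $z$ lies on a stepped arc, by (R3). Thicken this arc, stopping just before its corners. The left side at the top and the right side at the bottom are blocked, as required.
\end{itemize}

By compactness, a finite family of good rectangles covers all such points at least $B$ times. Take $\dim Q+1$ generic perturbations of this family, and extend the sides of the rectangles to spectators. This is $D'$. Let $u_k$ be the state in which the first $k$ families occupy their northeast and southwest vertices, and the other families are parked. Then
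\[ x\cup u_k\ge y\cup u_l\quad\text{if $x,y$ are in the same class, $q(x)\ge q(y)$, and $k>l$.} \]
Put $\sigma_\chi(a)=x_a\cup u_{1+h(a)}$, where $h(a)$ is the height of $a$ in $Q$. Let $w_\s$ be the parking from Step 2 together with $u_0$.
\end{proof}

\section{Coefficient systems}\label{sec:coeff}

A \emph{rank one system} $\mathcal L$ on a poset consists of complexes $\mathcal L(x)$ with one-dimensional homology, and compatible quasi-isomorphisms $\mathcal L(x)\to\mathcal L(y)$ for $x\ge y$. On $\mathcal P(D)$, or on a convex subposet, it defines a complex $C(\mathcal L)=\bigoplus_x\mathcal L(x)\otimes x$, with
\[ d(f\otimes x)=df\otimes x+(-1)^{|f|}\sum_y\langle\partial_0x,y\rangle\, f|_y\otimes y. \]
The next lemma is a form of Koszul duality for posets.

\begin{lem}\label{lem:system}
Let $\partial$ be an odd differential on the span $C$ of $\mathcal P(D)$ that strictly decreases the order and has nonzero coefficients on covering relations. Then there are a rank one system $\mathcal L$ and a filtered chain map $C(\mathcal L)\to(C,\partial)$ that is a quasi-isomorphism on every convex subposet.
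\end{lem}

\begin{proof}
Let $\mathcal L(x)$ be the complex of linear maps $f:(C_{\le x},\partial_0)\to(C,\partial)$ such that $f(z)\in C_{\le z}$ for all $z\le x$. The structure maps are restrictions, and the chain map is $f\otimes x\mapsto f(x)$.

Filter $\mathcal L(x)$ by the generators $y$ of the target. The graded piece for $y$ is dual to the $\partial_0$-complex of $[y,x]$. By Lemma \ref{lem:poset}, it is acyclic unless $y=x$. So $f\mapsto\langle f(x),x\rangle$ is a quasi-isomorphism $\mathcal L(x)\to\C$. This proves the claim about convex subposets.

If $f$ is an even cycle and $x$ covers $y$, then
\[ \langle\partial x,y\rangle\langle f(x),x\rangle=\langle\partial_0x,y\rangle\langle f(y),y\rangle. \]
Hence the restrictions are quasi-isomorphisms.
\end{proof}

Let $V=\Z^b$, and let $\K$ be a rank one module over $\C[V]$. The area filtration shows that $\dim H(\CF\otimes\K)$ is at most the rank of $\CF$. Say that $\K$ is \emph{trivial over} a subgroup $V_0$ if it is quasi-isomorphic to $\C$ over $\C[V_0]$, up to a shift.

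\begin{lem}\label{lem:module}
\leavevmode
\begin{enumerate}
\item We have $\dim H(\Kos(V)\otimes_{\C[V]}\K)\le2^b$. If equality holds, then $\K$ is trivial over $V$.
\item Let $V=H_2(M)$. If $\K$ is trivial over $\ker c_1(\s)$, then $H(\CF(M,\gamma,\s)\otimes_{\C[V]}\K)$ and $SFH(M,\gamma,\s;\C)$ have the same dimension.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\K$ is semi-free. The filtration by Koszul degree gives the inequality in (1). If equality holds, its spectral sequence collapses. Then the map $\K\to\Kos(V)\otimes\K\simeq\C\otimes_{\C[V]}\K$ is injective on homology. Since $V$ acts trivially on the target, composing with a linear chain map to $\C$ gives a quasi-isomorphism of modules.

Part (2) is clear if $c_1(\s)=0$. Otherwise, write $V=V_0\oplus\Z t$ with $V_0=\ker c_1(\s)$, and let $W=H(\CF\otimes_{\C[V_0]}\K)$. Let $t$ act on $W$ through $\CF$. Then $W\cong H(\CF\otimes_{\C[V_0]}\C)$ as $\C[t^{\pm1}]$-modules. The latter has a Maslov $\Z$-grading in which $t$ has nonzero degree. So $W$ is free, of a finite rank $d$ that does not depend on $\K$.

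The action of $t$ on $\K$ gives an endomorphism $\tau$ of $W$. If $t$ acts on $H(\K)$ by $\rho\in\C^*$, then $\tau-\rho$ is nilpotent, by the area filtration. So $t-\tau$ has determinant $(t-\rho)^d$. It is therefore injective, with cokernel of dimension $d$. Finally, $\CF\otimes_{\C[V]}\K$ is quasi-isomorphic to the cone of the difference of the two actions. Its homology has dimension $d$, and the same holds for $\K=\C$.
\end{proof}

\section{Comparing the two theories}\label{sec:proofs}

In this section, we assume the following, which we prove in Section \ref{sec:inst}.

\begin{prop}\label{prop:inst}
Let $D$ be a rectilinear diagram for $(M,\gamma)$, and let $D'$ be obtained from it by adding spectators. There is a differential $\partial$ on the span of $\mathcal P(D')$ with the following properties.
\begin{enumerate}
\item It strictly decreases the order.
\item It is odd, and has nonzero coefficients on covering relations.
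\item There is an affine identification of the classes of $D$ with the gradings of $SHI(M,\gamma)$ such that, for every parking $w$ and class $\s$, the subquotient spanned by $\{x\cup w:x\in\s\}$ has homology $SHI(M,\gamma,\s)$.
\end{enumerate}
\end{prop}

\subsection{The twisted isomorphism}

\begin{thm}\label{thm:simul}
Let $(M_j,\gamma_j)$, for $1\le j\le k$, be balanced sutured manifolds with connected boundary. Suppose that they are obtained by attaching $2$-handles to one manifold $N$, and that each map $V=H_2(N)\to H_2(M_j)$ is an isomorphism. If $k>1$, assume also that every $SHI(M_j,\gamma_j)$ is nonzero. Then there are rank one modules $\K_\chi$ over $\C[V]$ such that, for every $j$, the graded dimensions of
\begin{equation}\label{eq:twist}
SHI(M_j,\gamma_j)\quad\text{and}\quad\bigoplus_\s H\bigl(\CF(M_j,\gamma_j,\s)\otimes_{\C[V]}\K_{c_1(\s)}\bigr)
\end{equation}
agree.
\end{thm}

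\begin{proof}
First consider a single manifold with a rectilinear diagram $D$. Take $D'$ from Proposition \ref{prop:spect}. Proposition \ref{prop:inst} and Lemma \ref{lem:system} give a rank one system $\mathcal L$ on $\mathcal P(D')$. The inequality of Proposition \ref{prop:spect} gives a quasi-isomorphism from $q^*\sigma_\chi^*\mathcal L$ to the restriction of $\mathcal L$ to the parked copy of $\s$.

The universal cover of $Q$ is contractible. So the homotopy colimit of $\sigma_\chi^*\mathcal L$ over this cover is a rank one module $\K_\chi$, and $\sigma_\chi^*\mathcal L$ is quasi-isomorphic to the system associated with this module. Therefore $C(q^*\sigma_\chi^*\mathcal L)\simeq\CF(\s)\otimes\K_\chi$. The claim now follows from Proposition \ref{prop:inst}(3).

In general, write $N$ as a handlebody with $2$-handles. After handle slides, the first $b$ of them are attached along null-homologous curves and give a basis of $V$. Remove the others. The hypotheses still hold, and $N$ is now as in Proposition \ref{prop:rect}.

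Apply Lemma \ref{lem:tunnel} to the $2$-handles of $M_j$, one at a time, with rapidly increasing $n$. We get a suture $\gamma_j'$ on $N$ and an integer $m_j>0$ with two properties.
\begin{itemize}
\item The graded dimension of $SHI(N,\gamma_j')$ pushes forward to $m_j$ times that of $SHI(M_j,\gamma_j)$, with an error of size less than $m_j/2$.
\item The complex $\CF(N,\gamma_j')$ consists of $m_j$ copies of $\C F$-summands equal to $\CF(M_j,\gamma_j)$ and a summand of rank less than $m_j/2$, up to homotopy equivalence.
\end{itemize}
Graded dimensions have integer coefficients, so it suffices to prove the claim for the $(N,\gamma_j')$.

Combine $\gamma_1'$ and $\gamma_2'$ using Lemma \ref{lem:parent}. Extend the other sutures so that the new handles are contact $1$-handles for them, and repeat. We end with one sutured manifold, to which Proposition \ref{prop:rect} applies. So the claim holds for it.

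It remains to pass from a manifold given by Lemma \ref{lem:parent} to its two constituents. For each slit, both groups in \eqref{eq:twist} are supported in two adjacent degrees. On the instanton side both degrees occur, because both constituents have nonzero homology. Hence the translation that identifies the graded dimensions matches these degrees. By (I2), the claim holds for both constituents.
\end{proof}

Theorem \ref{thm:twist} is the case $k=1$.

\subsection{Determining the modules}
Write $Y(1)$ for the complement of a ball in $Y$, with one suture. The following is a version of a result of Cochran, Gerges, and Orr \cite{CGO}.

\begin{lem}\label{lem:bord}
Let $M$ have connected boundary, and let $V=H_2(M)$. Let $Y_1,\dots,Y_k$ be closed manifolds with identifications $H_2(Y_j)=V$. If all the triple products vanish, then $M$ and the $Y_j(1)$ are obtained by attaching $2$-handles to one manifold $N$, and the inclusions induce the given identifications with $H_2(N)$.
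\end{lem}

\begin{proof}
The isomorphism $V=H^1(M,\partial M)$ gives a map $f:M\to T^b$ that is constant on the boundary and surjective on $\pi_1$. Extend it by a constant to $Y=M\cup(\text{handlebody})$. There are also maps $f_j:Y_j\to T^b$. The bordism classes of these maps in $\Omega_3(T^b)=H_3(T^b)$ are the triple products. So there is a bordism from $Y$ to $Y_j$ over $T^b$.

Since both ends surject onto $\pi_1(T^b)$, each $1$-handle and $3$-handle can be traded for a $2$-handle, by surgery on a circle with null-homotopic image. Thus $Y_j$ is surgery on a link $L_j\subset M$, and $f$ is null-homotopic on $L_j$. Make the links disjoint, join their components to $\partial M$ by arcs, and let $N$ be the exterior of the result. The maps $f$ and $f_j$ are null-homotopic on the complements of $N$ in $Y$ and $Y_j$. So every class in $V$ is represented by a closed surface in $N$. The maps from $H_2(N)$ are injective because only $2$-handles are attached.
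\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $SHI(M,\gamma)=0$. Write $M=M'\#Y$ with $M'$ irreducible and $Y$ closed, so that $SHI(M)=SHI(M')\otimes I^\#(Y)$. Since $I^\#(Y)\ne0$ \cite{Sc,BS2}, the manifold $M'$ is not taut \cite{KM1}. Hence $SFH(M,\gamma)=0$ \cite{Ju1}. From now on, $SHI(M,\gamma)\neq0$.

Let $V=H_2(M)$ have rank $b$. By Theorem \ref{thm:simul} and Lemma \ref{lem:module}(2), it suffices to arrange that $\K_\chi$ is trivial over $\ker\chi$ for the finitely many $\chi$ that occur in a diagram for $M$.

Apply Lemma \ref{lem:bord} and Theorem \ref{thm:simul} to $M$ together with $\#^bS^1\times S^2$. We get
\[ 2^b=\dim I^\#(\#^bS^1\times S^2)=\dim H(\Kos(V)\otimes\K_0). \]
So $\K_0$ is trivial, by Lemma \ref{lem:module}(1). This proves the theorem for $b\le1$.

For $b\ge2$, include one more closed manifold for each nonzero $\chi$. Its divisibility is $2g-2$ for some $g\ge2$. Let $Z$ be the zero surgery on a fibered knot of genus $g$, and let $Y_\chi=Z\#(\#^{b-1}S^1\times S^2)$. Identify $H_2(Y_\chi)$ with $V$ so that the spheres span $V_0=\ker\chi$. By the case $b=1$ and the K\"unneth formulas,
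\begin{equation}\label{eq:model}
\dim I^\#(Y_\chi)=\dim\widehat{HF}(Y_\chi).
\end{equation}

Consider the right side of \eqref{eq:twist} for $Y_\chi$. The class with $c_1=0$ contributes the dimension of its Heegaard Floer group, since $\K_0$ is trivial. For any other class $\s$, the complex $\CF(Z,\s)$ is graded with a variable of nonzero degree, so it is homotopy equivalent to a free module of rank $d_\s=\dim\widehat{HF}(Z,\s)$. This class contributes
\[ d_\s\dim H\bigl(\Kos(V_0)\otimes_{\C[V_0]}\K_{c_1(\s)}\bigr)\le2^{b-1}d_\s=\dim\widehat{HF}(Y_\chi,\s). \]
By \eqref{eq:model}, all these inequalities are equalities. Since $Z$ fibers with genus $g$, we have $d_\s\ne0$ when $c_1(\s)=\chi$. Lemma \ref{lem:module}(1) shows that $\K_\chi$ is trivial over $V_0$.
\end{proof}

\section{Cubes of bypasses}\label{sec:cube}

Let $X$ be a balanced sutured manifold, and let $E_1,\dots,E_\ell\subset\partial X$ be disjoint disks, each of which carries a bypass triple. Label the three sutures in each disk by $\infty,0,1$, in the order of the exact triangle. We get sutures $\gamma_u$ for $u\in\{\infty,0,1\}^\ell$. Choose surfaces that span $H_2(X,\partial X)$ and miss the disks. They grade all the groups $SHI(X,\gamma_u)$.

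\begin{prop}\label{prop:cube}
There is a finite-dimensional complex $K=\bigoplus_{u\in\{0,1\}^\ell}K_u$, graded by the chosen surfaces, whose differential does not decrease $u$. The subquotient given by a face of the cube has homology $SHI(X,\gamma_u)$, with its gradings, where $u$ is $\infty$ in the coordinates that vary on the face and agrees with the face elsewhere.
\end{prop}

\begin{proof}
Attach a contact $1$-handle in each disk. By \cite[Section 4]{BS1}, there is a knot near each handle whose surgery triad gives the three sutures, with a contact $1$-handle attached. Let $L$ be the union of these knots. The surgered manifolds have the same boundary, so we can close them up using the same data. We do this so that the chosen surfaces extend to closed surfaces $\bar S$ \cite{Li,GL}. These surfaces and the distinguished surface $R$ miss $L$.

The bundles in the surgery cube of \cite{Sc} differ from the usual bundle along curves near $L$. These curves can be pushed out through the sutured boundary, so every vertex is still a closure with one of its allowed bundles. The construction in \cite[Section 6]{Sc} gives a complex filtered by $\{\infty<0<1\}^\ell$, whose vertices are the instanton complexes. Each three-term subquotient obtained by fixing all but one coordinate is acyclic.

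For a closed surface $A$ that misses $L$, the operator $\mu(A)$ extends to a filtered chain map of this complex. This is the construction that Xie \cite[Section 5]{Xi} carries out for the cube of resolutions. Each cobordism in the cube contains $\mathbb R\times A$. Over the same families of metrics, count pairs of a number $t$ and an instanton in the divisor for $\{t\}\times A$. The moduli spaces involved have dimension less than eight, so there is no bubbling. Breaking along an intermediate vertex, with the surface on one side or the other, gives $\partial\mu=\mu\partial$. The remaining faces of the families are broken along three-spheres near $L$. They contribute nothing, by the dimension count that is used for $\partial^2=0$, because the divisor condition is imposed outside these spheres.

Take a linear combination of $\mu(R)$ and the $\mu(\bar S)$ with rationally independent coefficients. The projections to its generalized eigenspaces are polynomials in it, so they split the complex together with all its subquotients. (Compare \cite{GZ,TY}.) Keep the summands that correspond to the top eigenvalue of $\mu(R)$, and let $K$ be their part over $\{0,1\}^\ell$. The acyclicity of the three-term complexes identifies the homology of each face, one coordinate at a time.
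\end{proof}

Now let $X$ be the exterior of $r$ null-homologous tunnels, with meridians $m_1,\dots,m_r$, and fix positive integers $n_1,\dots,n_r$. Choose a twisting annulus on the wall of each tunnel, and divide the $j$th one into $n_j$ identical annuli. In each, put a disk for the triple $(\gamma_T,\Gamma_n,\Gamma_{n+1})$. Choose the surfaces so that $S_j$ crosses the $j$th twisting annulus once, in the same way in each of its parts, and so that there are no other intersections with the twisting annuli.

\begin{lem}\label{lem:lattice}
There is a graded complex $\widetilde K$, filtered by $v\in\prod_j\{0,\dots,n_j\}$, with the following properties.
\begin{enumerate}
\item Let $J\subset\{1,\dots,r\}$. The subquotient in which $v_j$ has a fixed positive value for $j\in J$, and $v_j\le k_j$ for $j\notin J$, computes $SHI$ of $X$ with the suture $\gamma_T$ on the tunnels in $J$ and $\Gamma_{k_j}$ on the others.
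\item Increasing the fixed value $v_j$ by one, for $j\in J$, shifts the grading of this group by $\epsilon m_j$, where $\epsilon=\pm1$ is a universal sign.
\end{enumerate}
\end{lem}

\begin{proof}
The quotients $K_{\le e}=\bigoplus_{u\le e}K_u$, for $e\in\{0,1\}^\ell$, form a strictly commutative cube under the projections. Let $\widetilde K$ be its total complex. Give $K_{\le e}$ the filtration level $v$, where $v_j$ is the position of the last $1$ among the coordinates of $e$ on tunnel $j$, or $0$ if there is none.

Letting a coordinate of $e$ vary replaces a complex by the kernel of the projection, up to a shift; this sets that coordinate of $u$ to $1$. A coordinate of $e$ fixed at $0$ sets that of $u$ to $0$, and one fixed at $1$ lets it vary. So the subquotient in (1) is quasi-isomorphic to a face of $K$, and Proposition \ref{prop:cube} applies.

For $j\in J$, the suture on tunnel $j$ consists of a meridian in the annulus numbered $v_j$, and a finger on each side of it. Retract the fingers. By (I1), each annulus that a finger passes through contributes a shift that only depends on the side. So increasing $v_j$ shifts the grading by $\epsilon m_j$, for a universal constant $\epsilon$.

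To find $\epsilon$, take a trivial arc in a ball. Here $\gamma_T$ has one-dimensional homology. By (I2) for the meridian disk of the solid torus, the extreme nonzero degrees for $\Gamma_n$ are $n+O(1)$ apart. Hence $|\epsilon|=1$.
\end{proof}

\section{The instanton differential}\label{sec:inst}

We now prove Proposition \ref{prop:inst}. Let $M'$ be the sutured manifold of $D'$. A vertical arc over a region is usually not null-homologous, so it does not give a filtration. We use weights instead.

\subsection{The tunnels}
Choose a finite list of weights $\xi_1,\dots,\xi_r$ for $D'$ that contains the following.
\begin{itemize}
\item[(a)] Generators of the cone of weights.
\item[(b)] For each rectangle or bigon that gives a covering relation, a weight that is positive exactly outside it.
\item[(c)] The indicator function of each unblocked region of $D'$ that lies in a blocked region of $D$.
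\end{itemize}
The weights in (b) exist by Stiemke's lemma, because every nonzero periodic domain takes both signs on the remaining bigons. The functions in (c) are weights because periodic domains vanish on those regions.

Let $T_j$ be a vertical tangle with $\xi_j(A)$ strands over each region $A$. It is null-homologous, since $H_1(M',\partial M')$ is torsion free. For a set $J$ of indices, let $M'_J$ be the exterior of $\bigcup_{j\in J}T_j$, with meridional sutures. Its diagram is obtained from $D'$ by adding holes.

We recall the mixed tangle construction of \cite[Section 2]{BLY}. It attaches contact $1$-handles to $M'$, and joins the strands of $T_j$ through them into one null-homologous arc. The product disks of these handles become annuli in the exterior of the arc. Restrict to the summand of degree zero for all these annuli. For the suture $\gamma_T$, this summand is the instanton homology of the exterior of $T_j$ \cite[(2.3)--(2.5)]{BLY}. When the tunnel is filled back in, it is the whole group \cite[Lemma 2.2]{BLY}.

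Do this for every $j$, and let $X$ be the exterior of the $r$ resulting tunnels. We choose the auxiliary arcs in $R_\pm$ to reach the suture along $\partial F$, away from the spectators. Apply Lemma \ref{lem:lattice}, with the twisting annuli placed at the bypass used in \cite{BLY}. From now on, $\widetilde K$ denotes the summand of degree zero for all the annuli.

\subsection{The generators}
If all $v_j$ are positive, the graded piece of $\widetilde K$ at $v$ has homology $SHI(M'_{\{1,\dots,r\}})$. Every region is blocked in the diagram of this manifold. Its generators lie in distinct classes. Indeed, if a domain from $x$ to $y$ has all weights zero, then $x\ge y\ge x$ by Lemma \ref{lem:poset}.

By (I3), this homology has a homogeneous basis indexed by $\mathcal P(D')$, with the same relative gradings as in Heegaard Floer theory. Let $a_j(x)$ be the $S_j$-degree of $x$. For a domain $\phi$ from $x$ to $y$, we have $a_j(x)-a_j(y)=\pm\xi_j(\phi)$, with a sign that does not depend on $j$.

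Cancel the part of the differential of $\widetilde K$ that preserves $v$. There remain generators $(x,v)$ for positive $v$, and \emph{boundary generators} with some $v_j=0$. After a translation, the $S_j$-degree of $(x,v)$ is $a_j(x)+\epsilon v_j$. The $S_j$-degree of a generator with $v_j=0$ is bounded independently of $n_1,\dots,n_r$.

Let $C^\lambda\subset\widetilde K$ be the summand with $S_j$-degree $\lambda_j$ for all $j$. If each $\epsilon\lambda_j$ lies in $[0,n_j]$ and is sufficiently far from its ends, then $C^\lambda$ has no boundary generators. It has exactly one generator for each $x\in\mathcal P(D')$, at the level
\[ v_j=\epsilon(\lambda_j-a_j(x)). \]

Take $n_1\ll n_2\ll\dots\ll n_r$. Let $\mathrm{gr}_J$ denote the associated graded complex for the filtrations $v_j$ with $j\in J$. Apply Lemma \ref{lem:lattice}(1), and then use Lemma \ref{lem:tunnel}(2) to fill in the tunnels outside $J$, in decreasing order. Each step excludes an arbitrarily small proportion of the values of one $\lambda_j$. So we can fix $\lambda$ as above such that
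\begin{equation}\label{eq:gr}
H(\mathrm{gr}_JC^\lambda)\cong SHI(M'_J)\quad\text{for every }J,
\end{equation}
compatibly with the remaining gradings. Let $\partial$ be the differential of $C^\lambda$.

\subsection{The three properties}

\subsubsection*{Property (1)}
The differential preserves the grading by $H_1(M')$, which is torsion free. So if $y$ appears in $\partial x$, there is a domain $\phi$ from $x$ to $y$. Since $\partial$ decreases $v$, either $\xi_j(\phi)\ge0$ for all such $x,y$ and all $j$, or the reverse inequality always holds. In the second case, replace $\partial$ by its transpose; this does not change the graded dimensions of the homology of subquotients. By (a) and Lemma \ref{lem:poset}(1), we have $x>y$.

\subsubsection*{Property (2)}
Let $A$ be a rectangle or bigon as in (b), and let $J$ consist of the corresponding index. In the diagram for $M'_J$, all regions outside $A$ are blocked. After product disk decompositions, $M'_J$ is a union of balls: one for each $2$-handle, one over $A$, and one over each crossing outside $A$. They are joined along disks that meet the suture in four points, as in the proof of \cite[Proposition 3.1]{BLY}. By (I2) and its analogue, $\dim SHI(M'_J)=\dim SFH(M'_J)$.

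Consider the order given by nonnegative domains supported in $A$. Each of its connected components is a single point, a two-element chain, or the full Bruhat order on the points in $A$. By Lemma \ref{lem:poset}(2), $\dim SFH(M'_J)$ is the number of one-point components. The complex $\mathrm{gr}_JC^\lambda$ splits over the same components, and each one-point component contributes to its homology. By \eqref{eq:gr}, all the other components are acyclic.

A covering relation with domain $A$ forms a two-element component, so its coefficient in $\partial$ is nonzero. The differential $\partial$ is odd for the instanton $\Z/2$-grading. So this grading agrees with the Heegaard Floer one, up to a shift on each connected component of $\mathcal P(D')$.

\subsubsection*{Property (3)}
Let $J$ consist of the indices in (c), and let $w$ be a parking. In the diagram for $M'_J$, all four quadrants at each point of $w$ are blocked. Choose slits across each spectator on both sides of its point in $w$. Cutting along them and keeping the pieces that contain $w$ gives $D$ and some crosses, up to product disk decompositions. So $SHI(M,\gamma)$ is the summand of $SHI(M'_J)$ with the corresponding slit degrees.

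The slits miss the tunnels outside $J$. Hence they split the groups of Lemma \ref{lem:lattice}(1) for every index set containing $J$, and the differential of $\mathrm{gr}_J\widetilde K$ respects this splitting. When all the tunnels have meridional sutures, our summand belongs to the cut diagram with every region blocked. By (I2) and (I3), it is spanned by the generators $x\cup w$. So \eqref{eq:gr} identifies the homology of the span of these generators with $SHI(M,\gamma)$, as relatively graded vector spaces.

It remains to check that this identification of gradings does not depend on $w$. For any two parkings $w,w'$, cutting gives the same manifold with the same tunnels, up to product disks. So the two summands are copies of one group, with a grading shift between them. By (I1) and (I2), this shift is determined by the position of the grading surfaces relative to the slits and to the discarded strips of the spectators. It is therefore the same for all choices of sutures on the tunnels outside $J$. For the meridional sutures, it is the difference between the classes of $x\cup w$ and $x\cup w'$. Hence the same holds for the sutures $\Gamma_{n_j}$, and the two identifications agree. This completes the proof of Proposition \ref{prop:inst}. \qed

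\end{document}
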